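\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}\ }{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\it #1:}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\covol}{covol}
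\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The optimal spectral gap is out of reach for arithmetic lattices in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the symmetric space of a simple Lie group of type $B_r$, $D_r$, or $C_r$ with $r$ odd. We show that, for large $r$, the first eigenvalue of \emph{every} arithmetic quotient of $X$ is at most $C/r$ times the bottom of the spectrum of $X$. In particular, the theorem of Hide and Magee on near optimal spectral gaps has no analogue for quaternionic hyperbolic manifolds of large even quaternionic dimension. For closed arithmetic real hyperbolic manifolds of large even dimension $n$, we find the exact answer. The first eigenvalue is at most $n-2$, it equals $n-2$ for all congruence manifolds, and its values are dense in $[0,n-2]$.
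\end{abstract}

\section{Introduction}

Let $G$ be a non-compact simple Lie group with symmetric space $X$, and let $\Gamma$ be a lattice in $G$. Write $\lambda^0_{G/\Gamma}$ for the representation of $G$ on the square integrable functions of mean zero on $G/\Gamma$. This representation has a spectral gap \cite{Bekka}, and Bekka and Cornulier \cite{BC} extended this fact to all subgroups of finite covolume in all Lie groups. We ask how large the gap can be.

We measure it by $\lambda_1(\Gamma\bs X)$, the bottom of the spectrum of the Laplace operator on the functions of mean zero on $\Gamma\bs X$. The benchmark is the bottom $\lambda_0(X)$ of the $L^2$-spectrum of $X$. If $\lambda^0_{G/\Gamma}$ is tempered, then $\lambda_1(\Gamma\bs X)\geq\lambda_0(X)$. Selberg's conjecture predicts this inequality for the congruence subgroups of $SL_2(\ZZ)$.

Hide and Magee \cite{HM} constructed closed hyperbolic surfaces of growing genus with $\lambda_1\to1/4=\lambda_0(\HH^2)$. The first eigenvalues of arithmetic surfaces are even dense in $[0,1/4]$, by \cite{Magee1} in the non-compact case and \cite{HP} in the compact case. It is natural to ask whether other symmetric spaces behave in the same way. This is part of Sarnak's problem on bass note spectra \cite{Sarnak}. See \cite{Magee2} for an approach through strong convergence of permutation representations, and \cite{HPRT} for results in dimension three.

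We show that the answer is negative, by a wide margin, for most classical groups of large dimension. Let $\mathfrak g$ be either a complex simple Lie algebra or a non-compact real form of one. By its \emph{type} we mean the type of that complex algebra. We take for $G$ the automorphism group of $\mathfrak g$, with only complex linear automorphisms if $\mathfrak g$ is complex.

\begin{theorem}\label{Theo1}
For every $\eps>0$ there is $r_0$ with the following property. Assume that $\mathfrak g$ has type $B_r$, $D_r$, or $C_r$ with $r$ odd, where $r\geq r_0$. Scale the metric of $X$ so that its Ricci curvature is $-1$. Then every arithmetic lattice $\Gamma$ in $G$ satisfies
$$\lambda_1(\Gamma\bs X)\leq(4+\eps)\rank X .$$
\end{theorem}

In this normalization, $\lambda_0(X)$ is of order $r\rank X$. No assumption is made on the field of definition or on the level, and $\Gamma$ need not be a congruence subgroup. By the arithmeticity theorems, we obtain a statement about all lattices.

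\begin{corollary}\label{Cor1}
There is an absolute constant $C$ such that, if $\mathfrak g$ has one of the above types and $X$ is not a real hyperbolic space, then for large $r$ every lattice $\Gamma$ in $G$ satisfies
$$\lambda_1(\Gamma\bs X)\leq\frac Cr\,\lambda_0(X).$$
In particular, $\lambda^0_{G/\Gamma}$ is never tempered.
\end{corollary}

For instance, let $X$ be the quaternionic hyperbolic space of quaternionic dimension $n$, with curvature in $[-4,-1]$, so that $\lambda_0(X)=(2n+1)^2$. For large even $n$, every quotient of finite volume satisfies
$$8n\leq\lambda_1\leq(16+o(1))\,n .$$
The lower bound is the one given by Property (T); see \cite{Cor90}. So no lattice improves on that bound by much more than a factor $2$.

For the real hyperbolic space $\HH^n$ of curvature $-1$, we have $\lambda_0(\HH^n)=(n-1)^2/4$. Recall that an arithmetic hyperbolic manifold is of \emph{simplest type} if it is defined by a quadratic form. This is always the case when $n$ is even.

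\begin{theorem}\label{Theo2}
There is $n_0$ such that the following holds for $n\geq n_0$.
\begin{itemize}
\item[(i)] Every closed arithmetic hyperbolic $n$-manifold $M$ has $\lambda_1(M)\leq2(n-3)$.
\item[(ii)] If $M$ is of simplest type, then $\lambda_1(M)\leq n-2$, with equality if $M$ is a congruence manifold.
\item[(iii)] The numbers $\lambda_1(M)$, for $M$ closed and of simplest type, are dense in $[0,n-2]$.
\end{itemize}
\end{theorem}

Thus, in large even dimension, the closure of the bass note spectrum of closed arithmetic hyperbolic manifolds is exactly $[0,n-2]$, and not $[0,(n-1)^2/4]$. By Cheeger's inequality, all these manifolds have Cheeger constant at most $2\sqrt{n-2}$, whereas that of $\HH^n$ is $n-1$.

The closest earlier result is due to Burger, Li and Sarnak \cite{BLS}. They showed that geodesic submanifolds produce non-tempered spectrum, for example at $n-2$, as one goes up a congruence tower. This concerns sufficiently deep levels. It leaves open the possibility of better gaps for other levels, for non-congruence subgroups, or along families of incommensurable lattices. Theorem~\ref{Theo1} excludes all of these, since it applies to maximal lattices. In higher rank, the continuous spectrum can give such bounds for non-uniform lattices, so the main case there is the cocompact one.

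In the other direction, Bergeron and Clozel \cite{BeCl} determined the possible small eigenvalues of congruence hyperbolic manifolds. Their theorem relies on Arthur's classification \cite{Arthur}, and we use it only for Theorem~\ref{Theo2}. Without it, we obtain (i) and (ii) with the upper bounds $(2+o(1))n$ and $(1+o(1))n$.

The proof consists in finding, in every arithmetic quotient, a totally geodesic submanifold of small codimension whose neighbourhood has tiny relative volume. The principle that such a submanifold is incompatible with a large gap is already present in \cite{BLS}, and is exploited by Fr\k{a}czyk and Lowe \cite{FL}. The small volume comes from Siegel's formula and from the small volume of Euclidean balls in large dimension, as in the theorem of Conway and Thompson \cite{MH}. The work lies in making the estimate uniform in the number field, the form and the lattice. Claim (iii) uses random double covers, as in \cite{BL}, and an interpolation between them, as in \cite{Magee1,HP}.

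Our results leave open the case of non-arithmetic real hyperbolic manifolds, and that of groups of type $A$. We use the parity of $r$ in type $C_r$ at one point only, and we do not expect it to be necessary. We have not computed $r_0$ or $n_0$.

\section{Proofs of Theorem~\ref{Theo1} and Corollary~\ref{Cor1}}

In this section $C$ denotes absolute constants, and $C_\eps$ denotes constants that depend only on $\eps$. They may change from line to line. If a subset of $X$ is invariant under a lattice, its \emph{density} is the proportion of the quotient that it occupies. We write $\Delta={\rm div}\,{\rm grad}$.

\begin{lemma}\label{Tube}
Assume that $X$ has Ricci curvature $-1$. Let $\mathcal Y$ be a non-empty, locally finite, $\Gamma$-invariant family of complete totally geodesic submanifolds of codimension $\kappa\geq1$. Let $0<\eps<1/2$ and $\tau^2=\kappa/\eps+2\log(1/\eps)$. If the $\tau$-neighbourhood of $\bigcup\mathcal Y$ has density $\eta<1$, then
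$$\lambda_1(\Gamma\bs X)\leq\frac{(1+\eps)\,\kappa}{(1-\eps)(1-\eta)}.$$
\end{lemma}

\begin{proof}
Let $t$ be the distance to some $Y\in\mathcal Y$. Along a geodesic normal to $Y$, apply the index form to parallel fields in the directions tangent to $Y$, and to linear fields in the normal directions. As the sectional curvatures are non-positive and the Ricci curvature is $-1$, we get $\Delta t\leq(\kappa-1)/t+t$. Hence $g=e^{-t^2/2}$ satisfies $\Delta g\geq-\kappa g$.

Put $a=e^{-\tau^2/2}$ and $f_Y=(g-a)_+^{1+\eps}$. This function is $C^1$, and where $g>a$ we have
$$\Delta f_Y\geq(1+\eps)(g-a)^{\eps-1}g\,\bigl(\eps t^2g-\kappa(g-a)\bigr).$$
If $g\leq a/\eps$, then $t^2\geq\kappa/\eps$ and the right side is non-negative. Otherwise $g\leq(g-a)/(1-\eps)$. In both cases $\Delta f_Y\geq-\lambda f_Y$, with $\lambda=\kappa(1+\eps)/(1-\eps)$.

The function $f=\max_Yf_Y$ satisfies the same inequality in the sense of distributions. It is bounded, Lipschitz and $\Gamma$-invariant. Thus $\int|\nabla f|^2\leq\lambda\int f^2$ for the probability measure of $\Gamma\bs X$. Finally, $(\int f)^2\leq\eta\int f^2$ by the Cauchy--Schwarz inequality.
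\end{proof}

Let $K$ be a number field of degree $d$, and let $\delta_K$ be the absolute value of its discriminant. We denote archimedean places by $\sigma$ and finite places by $v$. Put $d_\sigma=[K_\sigma:\RR]$. Let $q_v$ be the order of the residue field at $v$, and $\pi$ a uniformizer.

\begin{lemma}\label{Poisson}
Let $E=\prod_\sigma E_\sigma$, where the $E_\sigma$ are Euclidean spaces of dimension at most $6$. Let $T\subset E$ be a lattice and $b>0$. Assume that $\prod_\sigma|t_\sigma|^{d_\sigma}\geq b^d$ for all non-zero $t\in T$. There is an absolute constant $C_0\geq1$ such that every product of balls of radius $C_0/b$ contains at least one point, and at most $C^db^{-\dim E}\covol(T)$ points, of the dual lattice $T^*$.
\end{lemma}

\begin{proof}
We can assume that $b=1$. Two distinct points of $T$ are at distance at least $1$ in some factor. Comparison with an integral therefore gives $\sum_{t\in T}\prod_\sigma(1+|t_\sigma|)^{-7}\leq C^d$.

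Let $w_\sigma\geq0$ be a fixed smooth function on $E_\sigma$, of integral $1$, positive on the open unit ball and zero outside. For $z\in E$ and $R\geq1$, Poisson's formula gives
$$\sum_{x\in T^*}\prod_\sigma w_\sigma\Bigl(\frac{x_\sigma-z_\sigma}R\Bigr)=R^{\dim E}\covol(T)\,(1+e),$$
where
$$|e|\leq C^d\sum_{t\neq0}\prod_\sigma(1+R|t_\sigma|)^{-9}\leq(C/R)^d.$$
Here we used $\prod_\sigma(1+R|t_\sigma|)^2\geq R^d$ for $t\neq0$. Choose $C_0$ so that $|e|\leq1/2$ for $R\geq C_0$, and take $R=C_0$ and $R=2C_0$.
\end{proof}

The next argument is borrowed from \cite{BSTTTZ}.

\begin{lemma}\label{Selmer}
At most $C^d\delta_K^{1/2}$ classes in $K^\times/K^{\times2}$ have even valuation at all finite places.
\end{lemma}

\begin{proof}
Let $\mu O_K=\mathfrak b^2$. By Minkowski's theorem, there is a non-zero $x\in\mathfrak b^{-1}$ with $|x_\sigma|\leq\delta_K^{1/2d}|\mu_\sigma|^{-1/2}$ for all $\sigma$. Then $\mu x^2$ is an integer of $K$ whose conjugates have modulus at most $\delta_K^{1/d}$. Count these integers by Lemma~\ref{Poisson}, taking for $T$ the inverse different.
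\end{proof}

We now recall how arithmetic lattices are described; see \cite{Margulis,PR}. For $r\geq5$, there are a number field $K$, a $K$-algebra $D$, and a non-degenerate form $h$ on a free right $D$-module $V$, of one of the following kinds:
\begin{itemize}
\item[(I)] $D=K$ and $h$ is symmetric (type $B_r$ or $D_r$);
\item[(II)] $D$ is a quaternion algebra, possibly split, $V=D^r$ and $h$ is hermitian (type $C_r$);
\item[(III)] $D$ is a quaternion division algebra, $V=D^r$ and $h$ is skew-hermitian (type $D_r$).
\end{itemize}
Let $\GG$ be the group of similitudes of $h$ modulo scalars. Then $G=\GG(K_{\sigma_0})$ for one place $\sigma_0$, the group $\GG(K_\sigma)$ is compact for $\sigma\neq\sigma_0$, and $\Gamma$ is an arithmetic subgroup of $\GG(K)$. The multiplier of a similitude defines a homomorphism $\mu:\GG(K)\to K^\times/K^{\times2}$, whose kernel consists of the classes of isometries. The same holds over $K_v$. The simply connected cover $\tG$ of the identity component of $\GG$ acts on $V$ by isometries.

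Our conventions are $h(xa,yb)=\bar ah(x,y)b$ and $h(y,x)=\theta\,\overline{h(x,y)}$, with $\theta=\pm1$. Put
$$S=\{z\in D:\bar z=\theta z\},\qquad Q(x)=h(x,x)\in S,$$
and $N=\dim_KV$, $s=\dim_KS$. So $s=1$ in cases (I) and (II), and $s=3$ in case (III). We assume that $N$ is large. Let $\langle t,z\rangle=\Tr_{K/\QQ}\Trd(tz)$, where $\Trd$ is the identity in case (I). We use the same notation for the local pairings.

For each $\sigma$, choose a basis $(e_i)$ of $V_\sigma$ in which $h=\sum\bar x_ia_iy_i$, with $a_i$ unitary for the standard positive involution of $D_\sigma$. The $a_i$ can be taken from a fixed finite list. This gives Euclidean norms on $V_\sigma$ and $S_\sigma$, which we use to define covolumes. For $\sigma\neq\sigma_0$ the norm on $V_\sigma$ is invariant under $\tG(K_\sigma)$. At $\sigma_0$ it defines a base point $x_0\in X$, and we put $|y|_{gx_0}=|g^{-1}y|$ for $g\in\tG(K_{\sigma_0})$.

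If $h$ has a signature $(p,q)$ at $\sigma_0$, with $p\geq q$, we take $e_1$ in the larger part. The orbit of $x_0$ under the stabilizer of $e_1$ is totally geodesic. Its codimension $\kappa$ is as follows.
$$
\begin{array}{l|lll}
{\rm(I)}&SO(p,q):\ q&SO_k(\CC):\ k-1&\\
{\rm(II)}&Sp(p,q):\ 4q&Sp_{2r}(\RR):\ 2r&Sp_{2r}(\CC):\ 4r-1\\
{\rm(III)}&SO(p,q):\ 2q&SO^*(2r):\ 2r-2&SO_{2r}(\CC):\ 4r-3
\end{array}
$$
In all cases $\kappa\leq4\rank X$. We will prove that, for large $r$,
\begin{equation}\label{goal}
\lambda_1(\Gamma\bs X)\leq(1+\eps)\,\kappa .
\end{equation}

Fix a maximal order $\OO$ in $D$. Let $\Pi$ generate the Jacobson radical of $\OO_v$. Thus $\Pi=\pi$ unless $D_v$ is a quaternion division algebra, in which case we call $v$ \emph{ramified}. An $\OO_v$-lattice $L$ is \emph{$\fa$-modular}, for a two-sided fractional ideal $\fa$, if $L=\{x\in K_vL:h(L,x)\subset\fa\}$. The first claim below is a form of Watson's transformation \cite{Watson}.

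\begin{lemma}\label{Local}
Let $v$ be a finite place.
\begin{itemize}
\item[(i)] Every compact group of similitudes of $V_v$ preserves an $\OO_v$-lattice $\La_v=L_0\perp L_1$, where $L_0$ is $\fa$-modular and $L_1$ is $\fa\Pi$-modular for some $\fa$, and $\dim_{K_v}K_vL_0\geq N/2$.
\item[(ii)] For such a lattice, let $\fc$ be the dual of $\fa$ for $\langle\ ,\ \rangle$, let $T_v=S_v\cap\fc$, and let $T_v^*$ be the dual of $T_v$ in $S_v$. Then $4T_v^*\subset Q(\La_v)\subset T_v^*$.
\item[(iii)] The image under $Q$ of the Haar probability measure of $\La_v$ has a continuous density $\beta_v$ with respect to that of $T_v^*$, and
$$\beta_v\leq|O_{K_v}/2O_{K_v}|^3\,(1+q_v^{-2}).$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The multipliers of a compact group are units. Take an invariant lattice $L$ which is maximal subject to $h(L,L)\subset\OO_v$, and put $L^\#=\{x:h(L,x)\subset\OO_v\}$. Let $k$ be minimal with $L^\#\Pi^k\subset L$. If $k\geq2$, then $L+L^\#\Pi^{k-1}$ contradicts maximality. So $k\leq1$. Lifting a complement of the radical of $h$ on $L/L\Pi$, we get $L=L'\perp L''$, with $L'$ unimodular and $L''$ modular of scale $\Pi\OO_v$. Then $L^\#=L''\Pi^{-1}\perp L'$, and one of $L$, $L^\#$ has the required form.

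(ii) The map ${\rm pr}(z)=(z+\theta\bar z)/2$ is the orthogonal projection onto $S_v$. Hence $T_v^*={\rm pr}(\fa)$, and this contains $Q(\La_v)$. Since $K_vL_0$ has large dimension, it contains a free totally isotropic $D_v$-submodule of rank one. This meets $L_0$ in a direct summand $x\OO_v$. By modularity, there is $y\in L_0$ such that $h(x,y)$ generates $\fa$. As $a$ runs through $\OO_v$, the element
$$Q(xa+2y)=4Q(y)+4\,{\rm pr}(\bar ah(x,y))$$
runs through $4T_v^*$.

(iii) Let $p$ be the residue characteristic, and $\psi$ a character of $\QQ_p$ with kernel $\ZZ_p$. The Fourier coefficients of the image measure are
$$g(t)=\int_{\La_v}\psi(\langle t,Q(x)\rangle)\,dx,\qquad t\in S_v/T_v.$$
Expanding the square, we see that $|g(t)|^2$ is at most the measure of the set of $z\in\La_v$ with $2\langle t,h(\La_v,z)\rangle\subset\ZZ_p$. The component $z_0\in L_0$ of such an element satisfies $2z_0t\in L_0\fc$.

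Let $k\geq0$ be minimal with $2\pi^kt\in\fc$. The image of $L_0$ under $z_0\mapsto2z_0t$, modulo $L_0\fc$, has at least $q_v^{kN/4}$ elements. This is checked directly when $D_v$ is a field, a matrix algebra or a division algebra. Hence $|g(t)|\leq q_v^{-kN/8}$. At most $|O_{K_v}/2O_{K_v}|^3q_v^{3k}$ classes $t$ correspond to a given $k$. Summing over $k$ gives the claim, for $N\geq48$.
\end{proof}

Let $\La$ be an $\OO$-lattice in $V$ whose localizations are as in Lemma~\ref{Local}. The local data define two-sided ideals $\fa$ and $\fc$ of $\OO$, the lattice $T=S\cap\fc$, and its dual $T^*$. Let $\widetilde\Gamma$ be the stabilizer of $\La$ in $\tG(K)$. Write $\tG_\infty$ and $V_\infty$ for the products of the archimedean completions.

We will use Siegel's formula in the following form. For invertible $m\in S$, the variety $Q=m$ is homogeneous under $\tG$, with semisimple simply connected stabilizer. The statement is the standard consequence of this fact, of the Hasse principle, of strong approximation, and of the Tamagawa numbers of both groups being $1$.

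\begin{proposition}\textbf{(\cite{Weil}; see also \cite{BR})}\label{Siegel}
Let $m\in S$ be invertible. Assume that $m\in Q(\La_v)$ for all $v$, and that $\tG_\infty$ is transitive on the non-empty set $\{y\in V_\infty:Q(y)=m\}$. Then $m\in Q(\La)$. Moreover, for every measurable $\Phi\geq0$ on $V_\infty$,
$$\int_{\widetilde\Gamma\bs\tG_\infty}\ \sum_{y\in\La,\ Q(y)=m}\Phi(g^{-1}y)\,dg
=\frac{\covol(T^*)}{\covol(\La)}\ \prod_v\beta_v(m)\int_{Q=m}\Phi\,d\omega_m .$$
Here $dg$ is the invariant probability measure, and $\omega_m=dy/dQ$ is the quotient of the Lebesgue measures.
\end{proposition}

\bigskip
\noindent\textbf{Proof of Theorem~\ref{Theo1}}

We first replace $\Gamma$ by a lattice adapted to a suitable $\La$. We then find a vector of $\La$ to which Lemma~\ref{Tube} applies.

\step{First step} we can assume that $\Gamma=\GG(K)\cap\prod_v\Gamma_v$, where $\prod_v\Gamma_v$ is a compact open subgroup of the finite adelic group. Indeed, $\Gamma$ is relatively compact in each $\GG(K_v)$. Being finitely generated, it is integral at almost all places. So it has finite index in a group of this form, and $\lambda_1$ can only increase when the lattice is enlarged.

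Let $\Gamma_v^0$ be the subgroup of $\Gamma_v$ on which $\mu$ has even valuation. It has index at most $2$. Its elements are represented by a compact group of similitudes with unit multipliers. Choose $\La_v$ for this group by Lemma~\ref{Local}. At almost all places, we have $\Gamma_v=\Gamma_v^0$ and we can take the localization of a fixed lattice, with $\fa=\OO_v$ and $L_1=0$. So the $\La_v$ define a lattice $\La$.

Consider the finitely many places $v\nmid2$ with $\Gamma_v\neq\Gamma_v^0$. Let $\cB$ be the set of those which are not ramified and have $L_1=0$. Let $\cA$ be the set of the others.

\step{Second step} we remove the places of $\cB$. Let $\GG_v^+$ be the image of $\tG(K_v)$ in $\GG(K_v)$. It is a normal subgroup of finite index. For $v\in\cB$, let $U_v$ be the product of $\Gamma_v^0$ with the image of the stabilizer of $\La_v$ in $\tG(K_v)$. This is a compact open subgroup. For $v\notin\cB$, put $U_v=\Gamma_v$. We show that $\Gamma'=\GG(K)\cap\prod_vU_v$ satisfies
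\begin{equation}\label{transfer}
\lambda_1(\Gamma\bs X)\leq\lambda_1(\Gamma'\bs X).
\end{equation}

For $v\in\cB$, choose $g_v\in\Gamma_v\setminus\Gamma_v^0$. We claim that $U_v$ and $g_v$ generate an unbounded group. Otherwise, let $\|\cdot\|$ be the standard norm with unit ball $\La_v$, and put
$$\alpha(x)=\sup_g|\mu(g)|_v^{-1/2}\|gx\|,$$
where $g$ runs through the similitudes representing that group. The balls of the norm $\alpha$ are $\OO_v$-lattices, invariant under the stabilizer of $\La_v$ in $\tG(K_v)$. Since $\La_v$ is modular and $v\nmid2$, this stabilizer and $\OO_v$ together act irreducibly on $\La_v/\pi\La_v$. So all these balls are multiples of $\La_v$, and the non-zero values of $\alpha$ form a single coset of $q_v^{\ZZ}$. But a similitude representing $g_v$ multiplies $\alpha$ by an odd power of $q_v^{1/2}$. This proves the claim.

Let $\GG_\cB$, $U_\cB$ and $\Gamma_\cB$ be the products of the groups $\GG(K_v)$, $U_v$ and $\Gamma_v$ over $v\in\cB$. Let $\Theta$ be the group of elements of $\GG(K)$ which lie in $\Gamma_v$ for all $v\notin\cB$. On
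$$\cH=L^2\bigl(\Theta\bs(X\times\GG_\cB)\bigr),$$
the right action of $\GG_\cB$ commutes with $\Delta$. Take $\lambda>\lambda_1(\Gamma'\bs X)$, and let $\cH_\lambda$ be the spectral subspace of $-\Delta$ for the interval $(0,\lambda]$. The $U_\cB$-invariant functions supported on $\Theta(X\times U_\cB)$ form a copy of $L^2(\Gamma'\bs X)$. So they include a non-zero $f\in\cH_\lambda$.

Let $E_v$ be the projection onto the $U_v$-invariant vectors, and put $P_v=E_vg_vE_v$. These are commuting contractions. They are self-adjoint, since $g_v^2\in U_v$. Suppose that $\xi\in\cH_\lambda$ is $U_\cB$-invariant and that $P_v\xi=-\xi$. Then $g_v\xi=-\xi$. By the claim and the Howe--Moore theorem \cite{HoM}, $\xi$ is invariant under $\GG_v^+$. By strong approximation, $\xi$ is then constant along $X$, and so $\xi=0$.

Therefore $\prod_v(1+P_v)$ is non-negative and injective on the $U_\cB$-invariant vectors of $\cH_\lambda$. The function $f_1=\prod_v(1+g_v)f$ lies in $\cH_\lambda$ and is $\Gamma_\cB$-invariant. It is non-zero, because
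$$\langle f_1,f\rangle=\Bigl\langle\prod_v(1+P_v)f,f\Bigr\rangle>0 .$$
Its support lies in $\Theta\bigl(X\times(\prod_v\GG_v^+)\Gamma_\cB\bigr)$. By strong approximation again, this set equals $\Theta(X\times\Gamma_\cB)$. Thus $f_1$ is a function on $\Gamma\bs X$, and (\ref{transfer}) follows.

\step{Third step} we estimate covolumes. Define $b>0$ by $b^{d\dim_KD}=[\OO:\fc]$, where the index is understood in the generalized sense. We claim that
\begin{equation}\label{covol}
\covol(\La)\covol(T)\geq C^{-Nd}\,\delta_K^{1/2}\,b^{(s-N/2)d}\prod_{v\in\cA}q_v^{1/2}.
\end{equation}

Let $\La^\vee$ be the dual of $\La$ for the form $\langle1,h(x,y)\rangle$. Locally it equals $L_0\fc\perp L_1\fc\Pi^{-1}$, so it contains $\La\fc$. We have $\covol(\La\fc)=b^{Nd}\covol(\La)$ and $\covol(\La)\covol(\La^\vee)\geq C^{-Nd}$. Hence
$$\covol(\La)\geq C^{-Nd}\,b^{-Nd/2}\,[\La^\vee:\La\fc]^{1/2}.$$
This provides a factor $q_v^{1/2}$ at each place where $L_1\neq0$. The remaining places of $\cA$ are ramified and have $L_1=0$. It suffices to show that $\covol(T)\geq C^{-d}\delta_K^{1/2}b^{sd}$, with an additional factor $q_v^{1/2}$ at each of them.

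In case (I), we have $T=\fc$ and there are no ramified places.

In case (II), $T=K\cap\fc$ is an ideal of norm at least $b^d$. We gain a factor $q_v^{1/2}$ at each ramified place where $\fc$ is an odd power of $\Pi$, that is, where $\fa$ is an even power of $\Pi$. This parity holds whenever $L_1=0$. Indeed, if $\La_v$ is $\Pi^j$-modular, the reduced norm of its Gram matrix has valuation $jr$. The reduced norm of a hermitian matrix is a square, and $r$ is odd, so $j$ is even.

In case (III), let $\mathfrak n=\Nrd(\fc)$, an ideal of norm $b^{2d}$. The form $\Trd(t\bar t')$ takes values in $\mathfrak n$ on $T$. So its discriminant ideal $\mathfrak d$ is contained in $\mathfrak n^3$. At a ramified place $v\nmid2$, this ternary form is anisotropic, so it cannot be a multiple of a unimodular form. There we have $\mathfrak d_v\subset\pi\mathfrak n_v^3$. Since $\covol(T)\geq C^{-d}\delta_K^{3/2}[O_K:\mathfrak d]^{1/2}$, this proves (\ref{covol}).

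\step{Fourth step} we choose $m$. Every non-zero $t\in T$ is invertible in $D$ and lies in $\fc$. Taking norms, we get $\prod_\sigma|t_\sigma|^{d_\sigma}\geq C^{-d}b^d$. By Lemma~\ref{Poisson}, every product of balls of radius $C/b$ meets $4T^*$.

For each $\sigma$, the map $z\mapsto\bar za_1z$ from $D_\sigma$ to $S_\sigma$ is a submersion at $z=1$. So there are an absolute constant $A$ and an element $m\in4T^*$ such that, for all $\sigma$,
$$m_\sigma=(A/b)\,\bar z_\sigma a_1z_\sigma,$$
with $z_\sigma$ in a fixed small neighbourhood of $1$. In particular $m$ is invertible. By Witt's theorem, the fibre $Q=m_\sigma$ is a single orbit of the isometry group. It is connected, by our choice of $e_1$. Hence it is the $\tG(K_\sigma)$-orbit of $(A/b)^{1/2}e_1z_\sigma$.

By Lemma~\ref{Local}(ii) and Proposition~\ref{Siegel}, there is $y_0\in\La$ with $Q(y_0)=m$. We have $|y_0|^2\leq C/b$ at the places $\sigma\neq\sigma_0$. There is also a totally geodesic submanifold $Y\subset X$ of codimension $\kappa$, an orbit of the stabilizer of $y_0$, on which $|y_0|_x^2\leq C/b$.

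Let $\tau$ be as in Lemma~\ref{Tube}, so that $\tau^2\leq C_\eps N$. The metric of $X$ is half the Killing form. On symmetric elements of $\mathfrak g$, the Killing form is at least $N/C$ times the square of the operator norm on $V_{\sigma_0}$. So moving a point by a distance $\tau$ changes norms by a factor at most $e^{C\tau/\sqrt N}\leq C_\eps$. The $\tau$-neighbourhood of $Y$ is therefore contained in
$$Z=\bigl\{x\in X:\ |y|_x^2\leq C_\eps/b\ \text{ for some }y\in\La\text{ with }Q(y)=m\bigr\}.$$

\step{Fifth step} the set $Z$ has very small density. Let $\Phi$ be the characteristic function of the product of the balls $|y_\sigma|^2\leq C_\eps/b$. We first show that
\begin{equation}\label{arch}
\int_{Q=m}\Phi\,d\omega_m\leq(C_\eps/N)^{Nd/2}\,b^{(s-N/2)d}.
\end{equation}
By homogeneity, we can assume that $b=1$ and work at one place. Each $m'$ in a ball of fixed radius around $m_\sigma$ has the form $\bar zm_\sigma z$, with $z$ close to $1$. Right multiplication by $z$ maps the fibre over $m_\sigma$ to the fibre over $m'$. It changes norms by a factor at most $2$, and fibre measures by a factor at most $C^N$. Integrating over $m'$, we bound the local integral by $C^N$ times the volume of a ball of radius $C_\eps$ in dimension $Nd_\sigma$. This volume is at most $(C_\eps/N)^{Nd_\sigma/2}$, which gives (\ref{arch}).

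By Lemma~\ref{Local}(iii), we have $\prod_v\beta_v(m)\leq8^d\zeta_K(2)\leq C^d$. Also $\covol(T^*)\leq C^d/\covol(T)$. The density of $Z$ is at most the left side of the formula in Proposition~\ref{Siegel}. The powers of $b$ in (\ref{covol}) and (\ref{arch}) cancel, and we obtain
\begin{equation}\label{dens}
{\rm density}(Z)\leq(C_\eps/N)^{Nd/2}\ \delta_K^{-1/2}\prod_{v\in\cA}q_v^{-1/2}.
\end{equation}

\step{Sixth step} we conclude. Let $\Gamma''$ be the kernel of $\mu$ on $\Gamma'$. Its elements are represented by isometries which preserve $\La$, so it preserves $Z$. The classes in $\mu(\Gamma')$ have even valuation outside $\cA$ and the at most $d$ places above $2$. By Lemma~\ref{Selmer},
$$[\Gamma':\Gamma'']\leq C^d\,\delta_K^{1/2}\,2^{|\cA|}.$$

The family $\Gamma'Y$ is locally finite, since $\La$ is discrete in $V_\infty$. Its $\tau$-neighbourhood is contained in the union of $[\Gamma':\Gamma'']$ translates of $Z$. Now $2q_v^{-1/2}\leq1$ for $v\in\cA$, except at the at most $d$ places with $q_v=3$. By (\ref{dens}), this neighbourhood has density
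$$\eta\leq(C_\eps/N)^{Nd/2}.$$
This tends to $0$ as $N\to\infty$, uniformly in $K$ and $\Gamma$. Lemma~\ref{Tube} and (\ref{transfer}) give (\ref{goal}), after renaming $\eps$. Since $\kappa\leq4\rank X$, the theorem follows. \hfill$\blacksquare$

\bigskip
\noindent\textbf{Proof of Corollary~\ref{Cor1}}

All lattices in $G$ are arithmetic. This is due to Margulis \cite{Margulis} in rank at least two, and to Corlette and Gromov--Schoen \cite{Cor92,GS} for $Sp(n,1)$.

The number $\lambda_0(X)$ is the square of the norm of the half sum of the positive restricted roots, counted with multiplicity. For $SO(p,q)$, with Ricci curvature $-1$, it equals
$$\frac1{p+q-2}\sum_{i=1}^q\Bigl(\frac{p+q}2-i\Bigr)^2 .$$
The other classical root systems give sums of the same kind. In each case, at least half of the $\rank X$ coordinates of the half sum are at least $r/C$, and the normalizing factor is at most $Cr$. Hence $\lambda_0(X)\geq r\rank X/C$, and we apply Theorem~\ref{Theo1}. \hfill$\blacksquare$

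\section{Proof of Theorem~\ref{Theo2}}

From now on, $\HH^n$ has curvature $-1$ and $\rho=(n-1)/2$. The constants $C,c>0$ may depend on $n$ and on a fixed base lattice. We need the following result.

\begin{proposition}\textbf{(\cite{BeCl})}\label{BeCl}
Let $M$ be a closed hyperbolic $n$-manifold defined by a congruence subgroup of the special unitary group of a form of kind (I) or (III). The spectrum of $M$ is contained in
$$\{j(n-1-j):\ j\in\ZZ,\ 0\leq j<\rho\}\ \cup\ [\rho^2-\tfrac14,\infty).$$
\end{proposition}

\step{First step} proof of (i) and (ii). Let $M=\Gamma\bs\HH^n$. As in the first step of the previous proof, $\Gamma$ has finite index in a congruence lattice $\widehat\Gamma$. The Ricci curvature is now $-(n-1)$, and $\kappa$ equals $1$ in case (I) and $2$ in case (III). By (\ref{goal}), for large $n$ we have $\lambda_1(\widehat\Gamma\bs\HH^n)<2(n-3)$ in case (I), and $\lambda_1(\widehat\Gamma\bs\HH^n)<3(n-4)$ in case (III).

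Apply Proposition~\ref{BeCl} to a torsion-free congruence subgroup of $\widehat\Gamma$. It improves these bounds to $n-2$ and $2(n-3)$ respectively, and they pass to the cover $M$. The same proposition gives $\lambda_1(M)\geq n-2$ when $M$ is a congruence manifold.

\step{Second step} we construct double covers. Fix a cocompact lattice $\Gamma_0=SO(h,O_K)$ of simplest type. The $K$-rational hyperplanes are dense, and the unit tangent bundle of the quotient is compact. So there is a family $\cW$ of such hyperplanes, consisting of finitely many $\Gamma_0$-orbits, such that every geodesic segment of length $C$ crosses one of them at an angle at least $c$. This family is locally finite.

For a large prime $p$, let $\Gamma(p)$ be the principal congruence subgroup of level $p$, and put $M_p=\Gamma(p)\bs\HH^n$. Then $\vol(M_p)\leq p^C$, the injectivity radius of $M_p$ is at least $c\log p$, and $\lambda_1(M_p)\geq n-2$.

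Moreover, a ball of radius $c\log p$ meets at most one hyperplane from each $\Gamma(p)$-orbit in $\cW$. Indeed, let $w$ be an integral normal vector and $\gamma\in\Gamma(p)$, with $\gamma w\neq w$. The vector $\gamma w-w$ is divisible by $p$, and is bounded at the places $\sigma\neq\sigma_0$. So $|\gamma w-w|_x\geq cp$ for every $x\in\HH^n$. On the other hand, $|w|_x\leq Ce^t$ if $x$ is at distance $t$ from $w^\perp$.

The set $\cW_p=\Gamma(p)\bs\cW$ therefore consists of embedded two-sided hypersurfaces of $M_p$, with collars of width $c\log p$. We call them \emph{walls}. A choice of signs $\omega\in\{\pm1\}^{\cW_p}$ defines a flat real line bundle on $M_p$, whose holonomy along a loop is the product of the signs of the walls crossed. Let $\lambda(\omega)$ be the least eigenvalue of its Laplace operator. If $\lambda(\omega)>0$, the associated double cover is connected and its first eigenvalue is $\min(\lambda_1(M_p),\lambda(\omega))$.

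\step{Third step} some $\omega$ satisfies $\lambda(\omega)\geq\rho^2-o(1)$ as $p\to\infty$. Put $R=\sqrt{\log p}$ and $k=\lceil\log p\rceil$. Let $A_\omega$ be the operator which integrates a section over the ball of radius $R$, using parallel transport. A chain of $2k$ segments of length at most $R$ crosses at most $L=CkR$ walls.

Let $\Omega$ be the set of pairs $(x,a)$, with $x\in M_p$, $a\subset\cW_p$ and $|a|\leq L$. Define an operator $B$ on $L^2(\Omega)$ as follows. Its kernel at $((x,a),(y,a'))$ is $1$ if $d(x,y)\leq R$ and the symmetric difference of $a$ and $a'$ is the set of walls crossed by the segment $[x,y]$. It is $0$ otherwise. Averaging over $\omega$ retains exactly the closed chains which cross each wall an even number of times. Hence
\begin{equation}\label{trace}
{\mathbb E}_\omega\Tr A_\omega^{2k}=\int_{M_p}B^{2k}\bigl((x,\emptyset),(x,\emptyset)\bigr)\,dx\leq p^C\,\|B\|^{2k-2}.
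\end{equation}

We estimate $\|B\|$ in the manner of Haagerup's inequality \cite{Haa}. Consider a pair at which the kernel is $1$, and let $\ell$ be the integer part of $d(x,y)$. Each hyperplane crossed by a lift of $[x,y]$ belongs to exactly one of $a$ and $a'$. Let $i$ be the integer part of the largest distance from $x$ to such a hyperplane belonging to $a$, with $i=0$ if there is none. Define $j$ in the same way, using $y$ and $a'$.

A hyperplane which crosses the segment at a point $z$, at an angle at least $c$, is at distance at least $d(x,z)-C$ from $x$ and at least $d(y,z)-C$ from $y$. Such crossings occur in every subsegment of length $C$. It follows that
$$i+j\geq\ell-C .$$

Now fix $\ell,i,j$ and $(x,a)$. At most $L$ hyperplanes belonging to $a$ come within distance $R$ of $x$. A hyperplane at distance at least $i$ is seen from $x$ under a solid angle at most $Ce^{-2\rho i}$. So the possible $(y,a')$ have measure at most $CLe^{2\rho(\ell-i)}$. Symmetrically, for fixed $(y,a')$, the possible $(x,a)$ have measure at most $CLe^{2\rho(\ell-j)}$. By Schur's test, this part of $B$ has norm at most $CLe^{\rho\ell}$. Summing over $\ell,i,j$, we get
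$$\|B\|\leq CLR^3e^{\rho R}.$$

By (\ref{trace}), some $\omega$ satisfies $\|A_\omega\|\leq(\log p)^Ce^{\rho R}$. If $\lambda(\omega)=\rho^2-u^2$ with $u>0$, the corresponding eigenvalue of $A_\omega$ is the integral of the spherical function over the ball of radius $R$. This is at least $ce^{(\rho+u)R}$. Therefore $u\leq C\log\log p/\sqrt{\log p}$, as required.

\step{Fourth step} we change one sign at a time. Fix $0<\lambda<n-2$. Assume that $\lambda(\omega)<\lambda$, and that $\omega'$ differs from $\omega$ at a single wall $W$. We claim that, for large $p$,
\begin{equation}\label{flip}
\lambda(\omega')\leq\lambda':=\lambda+C/(\log p)^2 .
\end{equation}

Let $\varphi$ be a unit eigensection for $\lambda(\omega)$. Choose functions with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\leq C/\log p$, such that $\chi_1$ is supported in the collar of $W$ and $\chi_2$ vanishes near $W$. Then
$$\|\nabla(\chi_1\varphi)\|^2+\|\nabla(\chi_2\varphi)\|^2\leq\lambda'\bigl(\|\chi_1\varphi\|^2+\|\chi_2\varphi\|^2\bigr).$$
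If $t$ is the distance to $W$, the function $(\cosh t)^{-(n-2)}$ is a positive eigenfunction on the collar, with eigenvalue $n-2$. Together with Kato's inequality, this gives $\|\nabla(\chi_1\varphi)\|^2\geq(n-2)\|\chi_1\varphi\|^2$.

Since $\lambda'<n-2$, the section $\chi_2\varphi$ is non-zero and has Rayleigh quotient at most $\lambda'$. It vanishes near $W$, so it is also a section of the bundle defined by $\omega'$. This proves (\ref{flip}).

Finally, pass from the constant signs $+1$, for which $\lambda(\omega)=0$, to the signs found in the third step, changing one wall at a time. As $\rho^2\geq n-2>\lambda$, there is a first $\omega$ along the way with $\lambda(\omega)\geq\lambda$. By (\ref{flip}), the associated double cover of $M_p$ has first eigenvalue in $[\lambda,\lambda']$. It is a closed arithmetic manifold of simplest type. Letting $p\to\infty$, we obtain (iii). \hfill$\blacksquare$

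\end{document}
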